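\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsfonts, amssymb, enumerate}
\usepackage[numbers, sort&compress]{natbib}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newcommand{\ep}{\epsilon}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\mc}{\mathcal{C}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lr}{\leftrightarrow}
\numberwithin{equation}{section}

\begin{document}
\title[Screening and rigidity at every temperature]{Screening and rigidity of the three-dimensional two-component Coulomb gas at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Coulomb gas, Debye screening, rigidity, hyperuniformity, Gaussian free field}
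\subjclass[2020]{60K35, 82B05, 82B20}

\begin{abstract}
The classical predictions about charge fluctuations in Coulomb systems assume that the system screens. In dimension three, the known proofs of Debye screening require the gas to be dilute or weakly coupled. This paper treats the charge-symmetric two-component Coulomb gas in dimensions $d\ge3$, at every temperature and every activity. For the lattice gas, we prove Debye screening: the effective potential and the correlations between local observables decay exponentially. Consequently, the net charge in any large set is asymptotically Gaussian, with variance of the order of the boundary. For the continuum gas of smeared charges, we prove the Stillinger--Lovett sum rule and a central limit theorem for smooth linear statistics, whose fluctuations have order $n^{1/6}$ for $n$ particles in dimension three. In particular, neither model has an insulating phase. No cluster expansion is used.
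\end{abstract}

\maketitle

\section{Introduction and results}
\subsection{Coulomb gases and rigidity}
A Coulomb gas is a random system of charges that interact through the Green's function of the Laplacian. In the one-component gas, all particles have the same charge and are held together by a background or an external potential. In the two-component gas, the particles have charges $+1$ and $-1$. Both systems are expected to be rigid, or hyperuniform. More precisely, the charge in a large region should be approximately Gaussian, with a variance that is proportional to the surface area and not to the volume~\cite{my80, lebowitz83, martin88}.

Chatterjee~\cite{chatterjee} proved that the variance has this order, up to a logarithmic factor, in a hierarchical version of the 3D one-component gas. He asked whether smooth linear statistics of $n$ particles fluctuate at order $n^{1/6}$ or $n^{1/3}$. For the hierarchical model, the answer $n^{1/6}$ was found by Ganguly and Sarkar~\cite{gs}. For the true one-component gas in dimension two, central limit theorems~\cite{ls, bbny} and hyperuniformity~\cite{leble} are known at all temperatures. In dimension three, Serfaty~\cite{serfaty} proved the upper bound $n^{1/3}$ and a conditional central limit theorem (see also~\cite{ch}). Lachi\`eze-Rey~\cite{lr} deduced a locally averaged form of hyperuniformity from this bound.

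\subsection{Screening}
The physical derivations of these predictions start from a more basic hypothesis. Each charge is assumed to surround itself with a compensating cloud, so that correlations decay rapidly despite the long range of the force. Exponential decay is called \emph{Debye screening}. A weaker property is \emph{perfect screening}, which says that the dielectric constant is infinite. It is equivalent to the sum rule of Stillinger and Lovett~\cite{sl}.

Screening can fail. In dimension two, the two-component lattice gas is an insulator at low temperature, as proved by Fr\"ohlich and Spencer~\cite{fs}. (For recent results on its screening phase, see~\cite{dl}.) Kosterlitz~\cite{kosterlitz} argued in 1977 that no such transition occurs above two dimensions, so that the gas should screen at all temperatures.

Debye screening in dimension three was proved by Brydges~\cite{brydges} on the lattice, by Brydges and Federbush~\cite{bf} in the continuum, and by Imbrie~\cite{imbrie} in the presence of a background. These proofs are expansions around the Debye--H\"uckel limit, and they need low density or high temperature. A survey is given in~\cite{bm}. The work closest to ours is that of G\"opfert and Mack~\cite{gm} on the Villain gas, in which each site carries an arbitrary integer charge. They proved screening in a dilute regime, and used a correlation inequality to show that the dual string tension is positive at all couplings. (Their paper is sometimes quoted for exponential decay at all couplings, for example in~\cite{cdh}. We do not treat the Villain gas here.) The inequalities of Fr\"ohlich and Park~\cite{fp} similarly carry bounds on quadratic forms from low activity to high activity. They do not control off-diagonal decay. To our knowledge, Debye screening for the gas of unit charges has not been proved outside the perturbative regime.

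\subsection{The models}
Fix $d\ge 3$, an inverse temperature $\beta>0$ and an activity $z>0$. A configuration consists of a random number $n$ of particles, with positions $x_j$ in a container $\Lambda$ and charges $e_j=\pm1$. Its probability density is
\begin{equation}\label{gas}
\frac1Z\,\frac{z^n}{n!}\exp\biggl(-\frac\beta2\sum_{i,j=1}^n e_ie_j\,w(x_i,x_j)\biggr).
\end{equation}

In the \emph{lattice gas}, $\Lambda$ is a finite subset of $\zz^d$ and $w=G_\Lambda$ is the inverse of $-\Delta$ with zero boundary values, where $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$. Physically, the walls are grounded.

In the \emph{continuum gas}, $\Lambda$ is a bounded Borel subset of $\rr^d$. Point charges of opposite signs would collapse, so each charge is smeared by a smooth radial probability density $\chi$, supported in the ball of radius $1/2$. Thus $w(x,y)=(\chi*G*\chi)(x-y)$, where $G$ is the Green's function of $-\Delta$ on $\rr^d$. When $d=3$ and $|x-y|\ge1$, this is exactly $1/(4\pi|x-y|)$. The terms with $i=j$ in \eqref{gas} only rescale $z$.

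On the lattice we set $\chi=\delta_0$ and interpret integrals as sums. In both models, define the linear statistics and the charge density by
\[
X(f):=\sum_{j=1}^n e_jf(x_j),\qquad q:=\sum_{j=1}^ne_j\,\chi(\cdot-x_j).
\]
They have mean zero by symmetry. We write $(f,g)$ for $\int fg$.

\subsection{Results on the lattice}
The effective potential between two infinitesimal test charges immersed in the gas is
\[
w^{\mathrm{eff}}_\Lambda(x,y):=G_\Lambda(x,y)-\beta\sum_{u,v\in\Lambda}G_\Lambda(x,u)\,\ee(q_uq_v)\,G_\Lambda(v,y)
\]
(see \cite[equation (1.32)]{bm}). The following theorem is the main result of this paper.

\begin{thm}[Debye screening at every temperature]\label{debyethm}
For any $d\ge3$, $\beta>0$ and $z>0$, there are positive constants $C$ and $c$ such that for every finite $\Lambda\subseteq\zz^d$ and all $x,y\in\Lambda$,
\[
0\le w^{\mathrm{eff}}_\Lambda(x,y)\le Ce^{-c|x-y|}.
\]
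Moreover, if $F$ and $F'$ take values in $[-1,1]$ and depend only on the particles in two disjoint sets $A$ and $A'$ respectively, then
\[
|\cov(F,F')|\le C^{|A|+|A'|}e^{-c\,\dist(A,A')}.
\]
\end{thm}

As $\Lambda\uparrow\zz^d$, the gas converges to a translation invariant limit. For a finite set $A$, let $X(A):=X(1_A)$ be the net charge in $A$ in this limit. Let $\partial A$ be the set of edges between $A$ and its complement. The next theorem establishes the predictions of~\cite{my80, lebowitz83} for this model, with no clustering hypothesis. The upper bound on the variance is classical and is included for completeness.

\begin{thm}[Surface law and central limit theorem]\label{surfthm}
For any $d\ge3$, $\beta>0$ and $z>0$, there is some $c>0$ such that for every finite $A\subseteq\zz^d$,
\[
c|\partial A|\le\var(X(A))\le\beta^{-1}|\partial A|.
\]
Along any sequence of sets with $|A|\to\infty$, the law of $X(A)/\sqrt{\var(X(A))}$ converges to $N(0,1)$. If $U\subseteq\rr^d$ is bounded, open and convex, with unit normal $\nu$, then
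\[
\lim_{L\to\infty}\frac{\var(X(LU\cap\zz^d))}{L^{d-1}}=-\frac12\sum_{v\in\zz^d}\ee(q_0q_v)\int_{\partial U}|v\cdot\nu|.
\]
\end{thm}

\subsection{Results in the continuum}
In a medium with dielectric constant $\varepsilon$, the variance of $(q,f)$ for a slowly varying $f$ is approximately $(1-\varepsilon^{-1})\beta^{-1}\|\nabla f\|_2^2$. The following theorem says that $\varepsilon$ is always infinite.

\begin{thm}[Perfect screening at every temperature]\label{slthm}
Consider the continuum gas with any $d\ge3$, $\beta>0$, $z>0$ and $\chi$. There are positive constants $C$, $c$ and $L_0$, not depending on $\Lambda$, with the following property. Let $f$ be a $C^2$ function supported in a cube $Q\subseteq\Lambda$ of side-length at least $L_0$. Then
\[
0\le\frac1\beta\|\nabla f\|_2^2-\var((q,f))\le C\|\Delta f\|_2^2.
\]
If moreover $\|\nabla f\|_\infty\le c$, then
\[
0\le\log\ee\bigl(e^{i(q,f)}\bigr)+\frac1{2\beta}\|\nabla f\|_2^2\le C\|\Delta f\|_2^2.
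\]
\end{thm}

\begin{thm}[Smooth linear statistics]\label{cltthm}
Let $f$ be a $C^2$ function on $\rr^d$ supported in $[0,1]^d$. Consider the continuum gas, with any fixed $d\ge 3$, $\beta$, $z$ and $\chi$, in containers $\Lambda_L\supseteq[0,L]^d$. Then as $L\to\infty$,
\[
L^{1-d/2}\sum_{j=1}^ne_jf(x_j/L)\longrightarrow N\bigl(0,\beta^{-1}\|\nabla f\|_2^2\bigr)
\]
in law, and the variance converges too.
\end{thm}

The limit is the Laplacian of a Gaussian free field. Since $\Lambda_L$ may be arbitrarily large, the theorem covers the macroscopic scale and all mesoscopic scales. If $\Lambda_L=[0,L]^3$, the expected number of particles is of order $L^3$, and so the fluctuations have order $(\ee n)^{1/6}$. This answers the two-component version of Chatterjee's question for the true Coulomb interaction.

Our proofs depend on charge symmetry, and they say nothing about the one-component gas. We also do not prove exponential decay in the continuum.

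\subsection{Ideas of the proofs}
The gas is equivalent to a massless field $\phi$ in the periodic potential $-2z\cos\phi$. In Section~\ref{perfectsec} we compare $\phi$, through one coarse-graining step and Ginibre's inequality~\cite{ginibre, fp}, with an integer-valued field at very low temperature. This is possible at any $\beta$ and $z$, because the stiffness of blocks of side $\ell$ grows like $\ell^{d-2}$. The comparison proves Theorems~\ref{slthm} and~\ref{cltthm}. On the lattice, it shows that the sign clusters of $\phi$ have finite expected size.

The main difficulty is to pass from a finite expected size to an exponential tail for the diameter. The usual proofs of sharpness~\cite{ab, drt} perturb the model in a direction that enlarges the clusters. Here any such perturbation, applied uniformly, favors the other wells of the cosine over the well at zero. In Section~\ref{debyesec} we instead tilt the measure by $(\sum_x\phi_x)^k$, which acts like a weak external field $h$ and marks some of the clusters. A Cauchy--Schwarz argument shows that for a suitable $k$, the marked clusters have density $o(h)$. Thus a long cluster can avoid them at a cost of $o(h)$ per site, while the tilt rewards it by an amount of order $h$ per site. This is consistent only if long clusters are exponentially rare. The Cauchy--Schwarz step refines an inequality of Regev and Stephens-Davidowitz~\cite{rsd}. The marks play the role of the ghost field of~\cite{ab}, and the idea of obtaining tail bounds from a small ghost density appears in~\cite{hutchcroft, vanneuville}.

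\section{Proof of perfect screening}\label{perfectsec}
\subsection{Notation}
Throughout, $J:=1/\beta$. The letters $C$ and $c$ denote positive constants that depend only on $d$, $\beta$, $z$ and $\chi$, and may change from line to line. For a random variable $Y$, let $[Y]_k:=(\ee|Y|^k)^{1/k}$. This section deals with both models.

Let $\phi$ be the centered Gaussian field with covariance $\beta G$ in the continuum and $\beta G_\Lambda$ on the lattice. In the second case, $\phi=0$ outside $\Lambda$. We write $\phi(f)$ for $(\phi,f)$, and $\ee_0$ for the Gaussian expectation. The squared Cameron--Martin norm is $J\|\nabla u\|_2^2$. The \emph{sine-Gordon measure} $\mu_\Lambda$ is the law of $\phi$ reweighted by $\exp(2z\int_\Lambda\cos(\chi*\phi))$. Its expectation is denoted by $\av{\cdot}$ or $\av{\cdot}_\Lambda$.

The Boltzmann factor in \eqref{gas} equals $\ee_0(e^{i\phi(q)})$. Summing over $n$, we get
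\begin{equation}\label{sg}
\ee(e^{iX(g)})=\frac1Z\,\ee_0\exp\biggl(2z\int_\Lambda\cos(\chi*\phi+g)\biggr).
\end{equation}
Let $f$ be a compactly supported $C^2$ function or, on the lattice, a function supported in $\Lambda$. Taking $g=\chi*f$ and shifting $\phi$ by $f$ gives
\begin{align}
\ee(e^{i(q,f)})&=e^{-\frac J2\|\nabla f\|_2^2}\,\av{e^{-J\phi(\Delta f)}},\label{char}\\
\var((q,f))&=J\|\nabla f\|_2^2-J^2\av{\phi(\Delta f)^2}.\label{varid}
\end{align}

\subsection{Preliminary calculations}
For nonnegative even continuous functions $W$ and $W'$ on $\rr^N$, write $W\succeq W'$ if
\[
(s,t)\mapsto W(s-t)W'(s+t)
\]
is a positive semidefinite kernel. By the Schur product theorem, such relations can be multiplied. We have $e^{-(x,Ax)/2}\succeq e^{-(x,A'x)/2}$ when $A\ge A'$, because this kernel has the form $g(s)g(t)e^{(s,(A-A')t)}$. We also have $e^{z\cos}\succeq e^{z'\cos}$ when $z\ge z'\ge0$, because
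\[
z\cos(s-t)+z'\cos(s+t)=(z+z')\cos s\cos t+(z-z')\sin s\sin t.
\]
The following lemma is Ginibre's inequality, together with a comparison of moments.

\begin{lmm}\label{ginlmm}
Let $\xi$ and $\xi'$ be independent random vectors whose densities $W$ and $W'$ have Gaussian tails and satisfy $W\succeq W'$. Then for any real function $A$ of at most exponential growth,
\begin{equation}\label{psd}
\ee\bigl(A(\xi'+\xi)A(\xi'-\xi)\bigr)\ge0.
\end{equation}
Consequently, if $Y=(f,\xi)$ and $Y'=(f,\xi')$, then
\begin{equation}\label{dom}
\ee(e^Y)\le\ee(e^{Y'}),\quad\ee(\cos Y)\ge\ee(\cos Y'),\quad [Y]_k\le4[Y']_k\ \text{ for } k\ge1.
\end{equation}
\end{lmm}
\begin{proof}
The joint density of $\xi'+\xi$ and $\xi'-\xi$ is a positive semidefinite kernel, which gives \eqref{psd}. Now let $A$ be a function of $u=(f,\cdot)$. The choices $\sinh(u/2)$ and $\sin(u/2)$ give the first two inequalities in \eqref{dom}. The choice $\mathrm{sign}(u)1_{\{|u|>v\}}$ gives
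\[
\pp(|Y|>|Y'|+v)\le\pp(|Y'|>|Y|+v)\le\pp(|Y'|>v).
\]
Thus $\pp(|Y|>2v)\le2\pp(|Y'|>v)$, which gives the third.
\end{proof}

When \eqref{dom} holds for all $f$, we say that the law of $\xi'$ \emph{dominates} the law of $\xi$. For a Gaussian measure reweighted by exponentials of cosines, we get a dominating measure by lowering some activities or by raising the covariance. This extends to degenerate covariances by adding a small multiple of the identity, and to integrals of cosines by taking Riemann sums. In particular, the Gaussian measure dominates $\mu_\Lambda$. We will call this \emph{Gaussian domination}.

Next, we compare periodic weights. For $\kappa>0$, let
\[
\vartheta_\kappa(t):=\sum_{b\in\zz}e^{-\kappa b^2/2}e^{ibt}=\sqrt{2\pi/\kappa}\,\sum_{n\in\zz}e^{-(t-2\pi n)^2/2\kappa}.
\]

\begin{lmm}\label{thetalmm}
\textup{(i)} Let $W(t)=\sum_ap(a)e^{iat}$ be a positive function, where $p$ is even, positive and summable. If $W\succeq W$, then $W\succeq\vartheta_{\kappa_0}$ for some $\kappa_0$.

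\textup{(ii)} For any $\kappa_0,\kappa>0$, we have $\vartheta_{\kappa_0}^m\succeq\vartheta_\kappa$ for all large integers $m$.
\end{lmm}
\begin{proof}
Let $W$ and $W'$ have Fourier coefficients $p$ and $p'$. Expanding the kernel, we see that $W\succeq W'$ if and only if the matrix given by
\begin{equation}\label{matrix}
K(a+b,a-b)=p(a)p'(b)
\end{equation}
is positive semidefinite. Entries whose indices have different parities are zero. When $W'=\vartheta_\kappa$, normalizing the diagonal turns these entries into
\[
R(a,b)e^{-\kappa b^2/2},\quad\text{where } R(a,b):=\frac{p(a)}{\sqrt{p(a+b)p(a-b)}}.
\]
Note that $\log R(a,b)=\sum_{|j|<|b|}(|b|-|j|)\log R(a+j,1)$, and that the weights in this sum add up to $b^2$.

If $W\succeq W$, the $2\times2$ minors of \eqref{matrix} give $R(a,1)\le p(0)/p(1)$. Hence $R(a,b)\le(p(0)/p(1))^{b^2}$, and the normalized matrix is diagonally dominant when $\kappa$ is large. This proves (i).

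Now let $W=\vartheta_{\kappa_0}^m$. Given $a$, choose $\theta$ such that the law on $\zz$ with weights $e^{-\kappa_0(j-\theta)^2/2}$ has mean $a/m$. The ratio $R(a,1)$ does not change if $p$ is replaced by the $m$-fold convolution of this law. Up to integer translations, these laws form a compact aperiodic family with uniformly Gaussian tails. So the local central limit theorem holds uniformly, and $\ep_m:=\sup_a|\log R(a,1)|\to0$. The normalized matrix therefore differs from the matrix with entries $e^{-\kappa b^2/2}$ by at most
\[
\sum_be^{-\kappa b^2/2}(e^{\ep_mb^2}-1)=o(1)
\]
in operator norm. On each parity class, the second matrix is a Toeplitz matrix with the strictly positive symbol $\vartheta_\kappa$. This proves (ii).
\end{proof}

The last preliminary result is a Peierls estimate. Let $\bb$ be a cube in $\zz^d$. Let $n:\bb\to\zz$ be a random function, defined up to an additive constant, with probability proportional to $\exp(-\tau\|\nabla n\|_2^2)$. Only the edges inside $\bb$ are counted.

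\begin{lmm}\label{lowlmm}
There is some $\tau_0=\tau_0(d)$ such that the following holds for $\tau\ge\tau_0$ and any $f:\bb\to\rr$ with zero sum. If $|(f,g)|\le\|\nabla g\|_1$ for all $g$, then $\ee(e^{(f,n)})\le e^{C\|f\|_2^2}$. In general, for any $k\ge1$,
\[
[(f,n)]_k\le Cv_k,\quad\text{where } v_k:=\sqrt k\,\|f\|_2+k^{d/(d-1)}\|f\|_\infty.
\]
\end{lmm}
\begin{proof}
Call two edges adjacent if they lie on a common unit square. A \emph{step} is a non-constant function $g:\bb\to\zz$, modulo constants, whose gradient has connected support. Let $s(g):=\|\nabla g\|_1$. The restriction of $\nabla n$ to a component of its support is curl-free, and is therefore the gradient of a step. So $n$ is uniquely a sum of steps $g_i$ whose gradients have disjoint non-adjacent supports. Deleting steps shows that any given steps all occur with probability at most $\prod_i e^{-\tau s(g_i)}$. Given the steps up to sign, their signs are independent and fair.

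Represent each step by a function with median zero. The Sobolev--Poincar\'e inequality and integrality give $\|g\|_1\le Cs(g)^{d/(d-1)}$. In particular, if $g(x)\ne0$, then $x$ is within distance $Cs(g)^2$ of the support of $\nabla g$. So there are at most $C^s$ steps with $s(g)=s$ and $g(x)\neq0$. Since $(f,g)^2\le\|g\|_1^2\sum_{x:g(x)\ne0}f(x)^2$, we get
\begin{equation}\label{stepsum}
\sum_{g:\,s(g)=s}(f,g)^2\le C^s\|f\|_2^2.
\end{equation}
Let $Y_k$ be the sum of $(f,g_i)$ over those $i$ for which $s(g_i)\le k$. Suppose that $|\lambda(f,g)|\le s(g)$ whenever $s(g)\le k$. Averaging over the signs and expanding the resulting product, we get, for $\tau_0$ large,
\[
\ee(e^{\lambda Y_k})\le\exp\biggl(\sum_{g:\,s(g)\le k}e^{-\tau s(g)}\bigl(\cosh(\lambda(f,g))-1\bigr)\biggr)\le e^{C\lambda^2\|f\|_2^2}.
\]
Taking $k=\infty$ and $\lambda=1$ proves the first claim.

For finite $k$, the condition holds with $\lambda=ck/v_k$, and so $\pp(|Y_k|>Cv_k)\le e^{-k}$. By \eqref{stepsum}, the variance of $(f,n)-Y_k$ is at most $Ce^{-k}\|f\|_2^2$. Hence $\pp(|(f,n)|>Cv_k)\le Ce^{-k}$ for all $k\ge1$. Integrating this tail bound proves the second claim.
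\end{proof}

\subsection{Estimates for the sine-Gordon field}
\begin{thm}\label{fieldthm}
\textup{(a)} Let $f=\operatorname{div}F$, where $F$ is a compactly supported vector field with $\|F\|_\infty\le c$. In the continuum, suppose that $F$ is $C^1$ and is supported in a cube $Q\subseteq\Lambda$ of side-length at least $L_0$. Then
\[
\av{e^{\phi(f)}}\le e^{C\|f\|_2^2}.
\]
\textup{(b)} On the lattice, for any $\Lambda$, any $f$ and any $k\ge1$, we have under $\mu_\Lambda$,
\[
[\phi(f)]_k\le C\bigl(\sqrt k\,\|f\|_2+k^{d/(d-1)}\|f\|_\infty\bigr).
\]
\end{thm}
\begin{proof}
In (b), we may subtract from $f$ a translate of $f$ that is supported outside $\Lambda$. So we may assume in both parts that $\int f=0$. On the lattice, let $Q$ be a large cube containing $\Lambda$ and the supports of $f$ and $F$. Since $\phi=0$ outside $\Lambda$, we may regard the cosine interaction as being present in all of $Q$.

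\emph{Step 1: blocks.} Let $r$ be a large integer, to be chosen later, and let $L_0:=r^3$. Divide $Q$ into equal cubic blocks of side-length $\ell\in[r^3,2r^3]$, indexed by a cube $\bb\subseteq\zz^d$. On the lattice, choose $Q$ so that $\ell=r^3$. Divide each block into $r^d$ equal sub-cubes $R_i$. Let $U_i$ be a unit cube, or a single site, at the center of $R_i$.

Take any $u$ in the Cameron--Martin space, and let $\bar u_b$ be its average over block $b$. Fix a block $o$. By the Sobolev and Poincar\'e inequalities,
\begin{equation}\label{block1}
\bar u_o^2+\sum_{b\sim b'}(\bar u_b-\bar u_{b'})^2\le C\ell^{2-d}\|\nabla u\|_2^2.
\end{equation}
For $R_i$ in block $b$, let $v_i:=\zeta_i\cdot(u-\bar u_b)$. Here $\zeta_i$ is a $1$-Lipschitz cutoff which equals $1$ within distance $1$ of $U_i$ and vanishes beyond distance $2$. The Sobolev--Poincar\'e inequality in $R_i$, with exponent $2d/(d-2)$, gives
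\[
\|\nabla v_i\|_2^2\le C\|\nabla u\|_{L^2(R_i)}^2+C(\bar u_{R_i}-\bar u_b)^2,
\]
where $\bar u_{R_i}$ is the average over $R_i$. The sum of the last term over one block $b$ is at most $Cr^d\ell^{2-d}\|\nabla u\|^2_{L^2(b)}$. Since $d\ge3$, we have $r^d\ell^{2-d}\le1$. Thus
\begin{equation}\label{block2}
\sum_i\|\nabla v_i\|_2^2\le C_0\|\nabla u\|_2^2,
\end{equation}
where $C_0$ depends only on $d$.

Define a matrix $A$ on $\bb$ by $(\psi,A\psi):=\tau_0(\psi_o^2+\|\nabla\psi\|_2^2)$. If $r$ is large, \eqref{block1} and \eqref{block2} give
\begin{equation}\label{contract}
(\bar u,A\bar u)+\frac{J}{2C_0}\sum_i\|\nabla v_i\|_2^2\le J\|\nabla u\|_2^2.
\end{equation}
Let $\psi$ be centered Gaussian with covariance $A^{-1}$. Independently, let $\phi_i$ be independent Gaussian fields on the whole space with covariance $2C_0\beta(-\Delta)^{-1}$. Inequality \eqref{contract} says that $u\mapsto(\bar u,(v_i))$ is a contraction between the Cameron--Martin spaces of $\phi$ and $(\psi,(\phi_i))$. Also, $\chi*u=\bar u_b+\chi*v_i$ on $U_i$. Therefore the covariance of the Gaussian family
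\[
\bar\phi_b\ \ (b\in\bb),\qquad\chi*\phi(x)\ \ (x\in\textstyle\bigcup_i U_i)
\]
is at most that of the family consisting of $\psi_b$ and $\psi_b+\chi*\phi_i(x)$.

\emph{Step 2: deepening the wells.} Set the activity to zero outside $\bigcup_iU_i$, raise the covariance as above, and integrate out the fields $\phi_i$. These are two dominations. They lead from the law of $\bar\phi$ under $\mu_\Lambda$ to the law with density proportional to
\[
e^{-(\psi,A\psi)/2}\prod_{b\in\bb}W(\psi_b)^{r^d},\quad\text{where } W(t):=\ee\exp\biggl(2z\int_{U_i}\cos(t+\chi*\phi_i)\biggr).
\]
The function $W$ does not depend on $i$, $r$ or $\ell$. Expanding the exponential shows that all of its Fourier coefficients are positive. Moreover, $W\succeq W$. Indeed, two independent copies of $\chi*\phi_i$ can be written as $\alpha-\alpha'$ and $\alpha+\alpha'$ with $\alpha,\alpha'$ i.i.d., and then
\[
W(s-t)W(s+t)=\ee\exp\biggl(4z\int_{U_i}\cos(s+\alpha)\cos(t+\alpha')\biggr).
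\]
Let $\kappa:=1/((4d+1)\tau_0)$. By Lemma \ref{thetalmm}, we can now fix $r$ so large that $W^{r^d}\succeq\vartheta_{\kappa_0}^{r^d}$ and $\vartheta_{\kappa_0}^{r^d}\succeq\vartheta_\kappa$. Two more dominations replace $W^{r^d}$ by~$\vartheta_\kappa$.

\emph{Step 3: passing to integers.} The resulting law of $\psi$ has the following description. Add independent $N(0,\kappa)$ variables to the coordinates of the Gaussian vector $\psi$ to get a vector $\xi$, and condition on $\xi\in(2\pi\zz)^\bb$. The conditioning is the limit of reweighting by $\exp(z'\sum_b\cos\xi_b)$ as $z'\to\infty$, so domination still applies. In particular, $\xi-\psi$ is dominated by i.i.d.\ $N(0,\kappa)$ variables. Since $A^{-1}+\kappa I\le2A^{-1}$, the vector $\xi$ is dominated by $2\pi n$, where $n\in\zz^\bb$ has weight $\exp(-\pi^2(n,An))$. Modulo constants, $n$ has the law in Lemma \ref{lowlmm}, with $\tau=\pi^2\tau_0$.

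\emph{Step 4: conclusion.} Let $\tilde f_b$ be the integral of $f$ over block $b$. By the Poincar\'e inequality, $\phi(f)-(\tilde f,\bar\phi)$ has variance at most $C\|f\|_2^2$ under the Gaussian measure, so this difference is controlled by Gaussian domination. We have $\|\tilde f\|_2\le C\|f\|_2$ and $\|\tilde f\|_\infty\le C\|f\|_\infty$. In part (a), the divergence theorem gives $|(\tilde f,g)|\le\ell^{d-1}\|F\|_\infty\|\nabla g\|_1$. Now apply the above dominations and Lemma \ref{lowlmm} to $(\tilde f,\bar\phi)$. Combining the terms by the Cauchy--Schwarz inequality gives (a), and combining them by the triangle inequality gives (b).
\end{proof}

\subsection{Proofs of the continuum results}
\begin{proof}[Proof of Theorem \ref{slthm}]
If $\|\nabla f\|_\infty\le c$, then symmetry and Theorem \ref{fieldthm}(a) give $1\le\av{e^{-J\phi(\Delta f)}}\le e^{C\|\Delta f\|_2^2}$. By \eqref{char}, this is the second assertion. The first follows by applying the second to $tf$ and letting $t\to0$.
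\end{proof}

\begin{proof}[Proof of Theorem \ref{cltthm}]
Let $f_L:=L^{1-d/2}f(\cdot/L)$. Then $\|\nabla f_L\|_2=\|\nabla f\|_2$, while $\|\nabla f_L\|_\infty$ and $\|\Delta f_L\|_2$ tend to zero. So Theorem \ref{slthm} proves both claims for $(q,f_L)=X(\chi*f_L)$. Differentiating \eqref{sg} twice gives
\[
\var(X(g))=2z\int_\Lambda g^2\av{\cos(\chi*\phi)}-4z^2\Bigl\langle\Bigl(\int_\Lambda g\sin(\chi*\phi)\Bigr)^2\Bigr\rangle\le2z\|g\|_2^2.
\]
Since $\chi$ is radial, $\|f_L-\chi*f_L\|_2\le C\|\Delta f_L\|_2\to0$. This completes the proof.
\end{proof}

Finally, $\ee n=2z\int_\Lambda\av{\cos(\chi*\phi)}$. By Gaussian domination, this is of the order of the volume of $\Lambda$, as claimed in the introduction.

\section{Proof of Debye screening}\label{debyesec}
\subsection{Notation}
From now on we work on the lattice. Distances are measured in the supremum norm. For a set $D$, let $D^+$ and $D^{++}$ be the sets of sites within distance $1$ and $2$ of $D$.

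Write $\phi_x=\sigma_xa_x$, where $a_x=|\phi_x|$. Given $\phi$, declare each edge $xy$ with $\phi_x\phi_y>0$ to be open with probability $1-e^{-2Ja_xa_y}$, independently. All other edges are closed. Let $\omega$ be the set of open edges. Its components, including isolated sites, are called \emph{clusters}. We write $\mc_x$ for the cluster of $x$, and $x\lr y$ if $y\in\mc_x$. The \emph{mass} of a set $D$ is $m(D):=\sum_{x\in D}a_x$. We keep the notations $\mu_\Lambda$ and $\av{\cdot}$ for the joint law.

The density of $(a,\omega)$ is proportional to
\begin{equation}\label{fk}
2^{\#\text{clusters}}\prod_{xy\in\omega}2\sinh(Ja_xa_y)\prod_{xy\notin\omega}e^{-Ja_xa_y}\prod_{x\in\Lambda}e^{-dJa_x^2+2z\cos a_x}.
\end{equation}
Given $(a,\omega)$, the clusters have independent fair signs. In particular,
\begin{equation}\label{twopt}
\av{\phi_x\phi_y}=\av{a_xa_y1_{\{x\lr y\}}}.
\end{equation}

A \emph{pattern} $\pi=(D,\eta,a_D)$ consists of a finite set $D$, a set $\eta$ of edges inside $D$, and positive numbers $a_x$ for $x\in D$. It \emph{occurs} if $D$ is a union of clusters and the restriction of $(\omega,a)$ to $D$ is $(\eta,a_D)$. Let $p_\Lambda(\pi)$ be the probability density of this event with respect to Lebesgue measure in $a_D$. The symbol $\int d\pi$ means summing over $(D,\eta)$ and integrating over $a_D$.

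\subsection{Preliminary calculations}
The field $\phi$ satisfies the FKG inequality. So does the pair $(a,\omega)$, even after reweighting by a product of functions of the individual $a_x$. This is standard (see, for example,~\cite{lo, pv}). Indeed, the density of $a$ is a product of single-site factors and an Ising partition function with couplings $Ja_xa_y$, so it satisfies the FKG lattice condition by Griffiths' inequalities. Given $a$, the law of $\omega$ is a random-cluster measure that increases with $a$.

Deleting a site $x$ from $\Lambda$ is the limit of reweighting by $e^{-ta_x}$ as $t\to\infty$. Thus $(a,\omega)$ is stochastically increasing in $\Lambda$.

\begin{lmm}\label{patlmm}
Let $\pi=(D,\eta,a_D)$ be a pattern with $D\subseteq\Lambda$.
\begin{enumerate}[\upshape(i)]
\item Given that $\pi$ occurs, the law of $(a,\omega)$ outside $D$ lies stochastically between $\mu_{\Lambda\setminus D^+}$ and $\mu_{\Lambda\setminus D}$.
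\item The density $p_\Lambda(\pi)$ can only increase if we delete sites of $\Lambda\setminus D$, or if we condition on the occurrence of a pattern on a set $S$ with $S^+\cap D=\emptyset$.
\item If $\pi'$ is obtained from $\pi$ by closing a set of edges $\xi\subseteq\eta$, then
\[
p_\Lambda(\pi)\le\exp\biggl(2J\sum_{xy\in\xi}a_xa_y\biggr)p_\Lambda(\pi').
\]
\end{enumerate}
\end{lmm}
\begin{proof}
By \eqref{fk}, the conditional law in (i) is $\mu_{\Lambda\setminus D}$ reweighted by a product of decreasing functions of the $a_y$ with $y\in D^+\setminus D$. Deleting these sites turns it into $\mu_{\Lambda\setminus D^+}$. This proves (i).

Let $F>0$ be a decreasing function of $(a_y)_{y\notin D}$. Reweighting by $F$ multiplies the density of $\pi$ by $\av{F\mid\pi}/\av F$, which is at least $1$ by (i). Both operations in (ii) are limits of such reweightings. Part (iii) is immediate from \eqref{fk}.
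\end{proof}

\begin{lmm}\label{uilmm}
Let $\ep(r):=\sup_{\Lambda,x}\av{|\mc_x|1_{\{|\mc_x|\ge r\}}}_\Lambda$. Then $\ep(1)<\infty$, and $\ep(r)\to0$ as $r\to\infty$.
\end{lmm}
\begin{proof}
By \eqref{twopt}, $\av{\phi_x\phi_y}_\Lambda$ increases to a nonnegative limit $\Gamma(x-y)$ as $\Lambda\uparrow\zz^d$. Theorem \ref{fieldthm}(b), with $k=2$ and $f$ the indicator of a large cube, gives $\sum_x\Gamma(x)\le C$. Since $\av{a_x}_\Lambda\ge\av{a_x}_{\{x\}}\ge c$, the FKG inequality and \eqref{twopt} give $\mu_\Lambda(x\lr y)\le C\Gamma(x-y)$. Thus the laws of $|\mc_x|$ increase with $\Lambda$ to a law that has a finite mean and does not depend on $x$.
\end{proof}

\subsection{Estimates for a tilted measure}
Let $L$ be a large integer. In this subsection and the next,
\[
\Lambda:=[-5L,5L]^d\cap\zz^d,\qquad N:=|\Lambda|,\qquad M:=\sum_{x\in\Lambda}\phi_x,\qquad\delta:=\frac1{4d}.
\]
For an even integer $k$, let $\mu^k$ be the measure $\mu_\Lambda$ reweighted by $M^k$, with expectation $\av{\cdot}_k$. Let $\mu^{k,\pm}$ be $\mu^k$ conditioned on $\pm M>0$. Define
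\[
Z_k:=\frac{\av{M^k}}{k!},\qquad u_k:=\frac{[M]_k}{\sqrt{kN}},\qquad h:=\sqrt{k/N}.
\]
All norms $[\,\cdot\,]_k$ refer to the untilted measure. The number $h$ should be thought of as the external field produced by the tilt. We will take $k$ in the range where
\begin{equation}\label{range}
L^{-1+\delta}\le h\le L^{-1+2\delta}.
\end{equation}
Since $2\delta(d+1)<1$, in this range we have
\begin{equation}\label{small}
k^{d/(d-1)}\le CL^{-c}\sqrt{kN}=CL^{-c}hN.
\end{equation}
By Theorem \ref{fieldthm}(b), it follows that $u_j\le C$ for all $1\le j\le4k$.

The next lemma says that for some $k$, the difference of two tilted fields looks like the difference of two untilted fields.

\begin{lmm}\label{difflmm}
For large $L$, there is an even $k$ satisfying \eqref{range} such that $u_k\ge c$ and, for every nonnegative function $B$ of polynomial growth,
\[
\bigl(\ee^{++}B(\phi'-\phi)\bigr)^2\le e^{Ck/\log L}\,\ee\bigl(B(\phi'-\phi)^2\bigr).
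\]
Here $\phi$ and $\phi'$ are independent, with law $\mu^{k,+}$ under $\ee^{++}$ and law $\mu_\Lambda$ under~$\ee$.
\end{lmm}
\begin{proof}
Let $s:=\phi'+\phi$ and $t:=\phi'-\phi$. These have the same law under $\ee$. By \eqref{psd}, the symmetric bilinear form $(A,B)\mapsto\ee(A(s)B(t))$ is positive semidefinite. Hence
\[
\bigl(\ee(A(s)B(t))\bigr)^2\le\ee(A(s)A(t))\,\ee(B(s)B(t))\le\ee(A(s)A(t))\,\ee(B(t)^2).
\]
Take any even $k\ge2$, and let $A(s):=(\sum_xs_x)^{2k}$ and $M':=\sum_x\phi'_x$. Then
\[
A(s)\ge(4MM')^k1_{\{M>0,\,M'>0\}},\qquad A(s)A(t)\le M^{4k}+M'^{4k}.
\]
Substituting these bounds gives
\begin{equation}\label{defect}
\bigl(\ee^{++}B(t)\bigr)^2\le\frac{32\av{M^{4k}}}{16^k\av{M^k}^4}\,\ee(B(t)^2)=32\Bigl(\frac{u_{4k}}{u_k}\Bigr)^{4k}\ee(B(t)^2).
\end{equation}
Taking $B=1$ shows that $u_{4k}\ge32^{-1/4k}u_k$. Since $\av{M^2}\ge\sum_x\av{\phi_x^2}\ge cN$, it follows that $u_k\ge c$ for all $k$ of the form $2\cdot4^i$. At least $c\log L$ consecutive numbers of this form satisfy \eqref{range}. The sum of $\log(u_{4k}/u_k)$ over these numbers telescopes and is at most $C$. So one of its terms is at most $C/\log L$. Now apply \eqref{defect} with this $k$.
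\end{proof}

Fix this $k$ from now on. For even $j\le k$, H\"older's inequality gives
\begin{equation}\label{zratio}
\frac{Z_{k+j}}{Z_k}\le k^{-j}\biggl(\frac{\av{M^{2k}}}{\av{M^k}}\biggr)^{j/k}\le\Bigl(\frac{C_1}h\Bigr)^j
\end{equation}
for a constant $C_1\ge1$. Note also that the density of the law of $(a,\omega)$ under $\mu^k$, relative to its law under $\mu_\Lambda$, is proportional to
\[
\av{M^k\mid a,\omega}=\sum_{x_1,\ldots,x_k}a_{x_1}\cdots a_{x_k}1_{\{\text{each cluster contains an even number of the }x_i\}}.
\]
This is an increasing function. Therefore
\begin{equation}\label{mono}
\av F_k\ge\av F\quad\text{for every increasing function $F$ of }(a,\omega).
\end{equation}

Let $b(a):=\min\{1,(2a-1)_+\}$ and $Y_{xy}:=b(a_x)b(a_y)1_{\{x\lr y\}}$. The next lemma shows that the tilt changes local connection probabilities by only $o(h)$ on average.

\begin{lmm}\label{locallmm}
For each $R$ there is a constant $C_R$ such that for large $L$,
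\[
\sum_{x,y\in\Lambda:\,|x-y|\le R}\bigl(\av{Y_{xy}}_k-\av{Y_{xy}}\bigr)\le\frac{C_R\,hN}{\sqrt{\log L}}.
\]
\end{lmm}
\begin{proof}
All sums over $x,y$ in this proof have the range displayed above. Let $\rho(u):=\sqrt{1+u^2}$, let $t:=\phi'-\phi$, and let $H:=\sum_{x,y}\rho(t_x+t_y)$.

\emph{Step 1: two positive tilts.} For a suitable $C_R$, the two variables
\[
U_\pm:=C_R\sum_xt_x\pm(H-\ee H)
\]
are increasing functions of $(\phi',-\phi)$, with mean zero under $\ee$. Let $j:=\lceil k/\log L\rceil$. By convexity,
\[
(U_++U_-)^{2j}\ge U_\pm^{2j}+2jU_\pm^{2j-1}U_\mp,
\]
and the last term has nonnegative mean by the FKG inequality. So $[U_\pm]_{2j}\le[U_++U_-]_{2j}$, which gives $[H-\ee H]_{2j}\le C_R[M]_{2j}$. Lemma \ref{difflmm} with $B=|H-\ee H|^j$ now shows that
\begin{equation}\label{plusplus}
\ee^{++}H-\ee H\le C_R[M]_{2j}\le C_R\sqrt{jN}\le\frac{C_R\,hN}{\sqrt{\log L}}.
\end{equation}

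\emph{Step 2: removing the signs.} By the FKG inequality, $\phi$ is stochastically larger under $\mu^{k,+}$ than under $\mu^{k,-}$. Let $g_x\ge0$ be the mean of $\phi_x$ under $\mu^{k,+}$. Couple the laws of $\phi_x+\phi_y$ under $\mu^{k,\pm}$ as $V^+\ge V^-$, and let $(W^+,W^-)$ be an independent copy of this pair. Since $|\rho'|\le1$ and $|\rho''|\le1$,
\begin{multline*}
\rho(V^+-W^-)+\rho(V^--W^+)-\rho(V^+-W^+)-\rho(V^--W^-)\\
\le(V^+-V^-)\min\{W^+-W^-,2\}.
\end{multline*}
Let $\ee^{kk}$ denote expectation when $\phi$ and $\phi'$ are independent with law $\mu^k$. Since $\mu^k=\frac12(\mu^{k,+}+\mu^{k,-})$ and $\rho$ is even, we get
\[
\ee^{kk}H-\ee^{++}H\le C_R\,(f,g),\quad\text{where } f:=\min\{g,1\}.
\]
Now $(f,g)$ is the mean of $\phi(f)$ under $\mu^{k,+}$. By H\"older's inequality, Theorem~\ref{fieldthm}(b) and the bound $\|f\|_2^2\le(f,g)$,
\[
(f,g)\le2[\phi(f)]_{2k}\frac{[M]_{2k}}{[M]_k}\le C\sqrt{k\,(f,g)}+Ck^{d/(d-1)}.
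\]
Thus $(f,g)\le Ck^{d/(d-1)}$. By \eqref{small}, the bound \eqref{plusplus} remains valid with $\ee^{kk}$ in place of $\ee^{++}$.

\emph{Step 3: passing to one copy.} For an even convex function $\gamma$, let
\[
\bar\gamma_{xy}:=\av{\gamma(\phi_x+\phi_y)\mid a,\omega}.
\]
This equals $\gamma(a_x+a_y)$ if $x\lr y$, and $\frac12(\gamma(a_x+a_y)+\gamma(a_x-a_y))$ otherwise. So it is increasing in $(a,\omega)$. The difference $\gamma(\phi_x+\phi_y)-\bar\gamma_{xy}$ is $\sigma_x\sigma_y$ times a nonnegative function of $(a,\omega)$, and $\av{\sigma_x\sigma_yM^k\mid a,\omega}\ge0$. Together with \eqref{mono}, this gives
\begin{equation}\label{convex}
\av{\gamma(\phi_x+\phi_y)}_k\ge\av{\bar\gamma_{xy}}_k\ge\av{\bar\gamma_{xy}}=\av{\gamma(\phi_x+\phi_y)}.
\end{equation}
Apply this first to $u\mapsto\av{\rho(u-\phi_x-\phi_y)}_k$, which removes the tilt from one copy. Then apply it to $\gamma(u):=\av{\rho(u-\phi_x-\phi_y)}$, which depends on $x$ and $y$. With this second choice, we get
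\[
\sum_{x,y}\bigl(\av{\bar\gamma_{xy}}_k-\av{\bar\gamma_{xy}}\bigr)\le\ee^{kk}H-\ee H\le\frac{C_R\,hN}{\sqrt{\log L}}.
\]

Since $\av{(\phi_x+\phi_y)^2}\le C$, we have $\gamma''\ge c$ on $[0,1/2]$, and so $\gamma'\ge c$ on $[1/2,\infty)$. The function $Y_{xy}$ vanishes unless $x\lr y$ and $a_x,a_y\ge1/2$. On this set, the derivatives of $\bar\gamma_{xy}$ in $a_x$ and $a_y$ are at least $c$, and so is its jump when $x$ and $y$ become connected. Hence $C\bar\gamma_{xy}-Y_{xy}$ is increasing. Applying \eqref{mono} to this function completes the proof.
\end{proof}

We now introduce the marks. Expanding $M^k$ in the signs of the clusters gives
\[
\frac{\av{M^k\mid a,\omega}}{k!}=\sum_{(n_\mc)}\prod_\mc\frac{m(\mc)^{n_\mc}}{n_\mc!},
\]
where the sum is over all assignments of even integers $n_\mc\ge0$ to the clusters with $\sum_\mc n_\mc=k$. Thus, for each even $k$, we may extend the law of $(a,\omega)$ under $\mu^k$ to the law
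\begin{equation}\label{marks}
\frac1{Z_k}\prod_\mc\frac{m(\mc)^{n_\mc}}{n_\mc!}\,\mu_\Lambda(da,d\omega)
\end{equation}
of $(a,\omega,(n_\mc))$. We will still call it $\mu^k$; the signs will not be used again under this measure. A cluster is \emph{marked} if $n_\mc>0$. Let $S$ be the union of the marked clusters. Unmarked clusters have weight $1$ in \eqref{marks}. So, given $S$, the pattern on $S$ and the marks, the rest of the configuration has the conditional law that appears in Lemma \ref{patlmm}.

\begin{lmm}\label{marklmm}
For large $L$, $\av{|S|}_k\le ChN/\sqrt{\log L}$.
\end{lmm}
\begin{proof}
Let $S':=\{x\in S:a_x\ge1\}$. We first show that
\begin{equation}\label{sprime}
\av{|S'|}_k\ge c\av{|S|}_k.
\end{equation}
Let $E_x$ be the event that $x\in S\setminus(S')^+$. On $E_x$, adding $2\pi$ to $a_x$ puts $x$ in $S'$. By \eqref{fk} and \eqref{marks}, it multiplies the density by at least $c\exp(-2\pi J\sum_{y\sim x}a_y)$. On $E_x$, the neighbors of $x$ in $S$ have $a_y<1$. By Lemma \ref{patlmm}(i), the values $a_y$ at the other neighbors have bounded conditional means given the pattern on $S$. So Jensen's inequality gives $\mu^k(x\in S')\ge c\mu^k(E_x)$. Since $|S|\le3^d|S'|+\sum_x1_{E_x}$, this proves \eqref{sprime}.

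Take two integers $R\gg r\gg1$, and define
\[
O_x:=\min\biggl\{1,\biggl(\sum_{y:\,|y-x|\le R}Y_{xy}-r+1\biggr)_+\biggr\},\qquad O:=\sum_xO_x.
\]
The variable $O_x$ is increasing, depends only on the cluster of $x$, and vanishes if $|\mc_x|<r$. The difference $\sum_yY_{xy}-O_x$ is also increasing. By \eqref{mono} and Lemma \ref{locallmm},
\begin{equation}\label{oupper}
\av O_k-\av O\le\frac{C_R\,hN}{\sqrt{\log L}}.
\end{equation}

Let us bound the contribution of $S$ to $O$ from below. Call $x\in S'$ \emph{isolated} if fewer than $r$ sites of $S'\cap\mc_x$ lie within distance $R$ of $x$. If $x\in S'$ is not isolated, then $O_x=1$. There are at most $k$ marked clusters, so those of diameter at most $R$ contain at most $C_Rk$ sites. In a marked cluster $\mc$ of larger diameter, take a maximal set of isolated sites at mutual distances greater than $R$. The balls of radius $R/2$ around them are disjoint, and each contains at least $R/2$ sites of $\mc$. It follows that $\mc$ has at most $2r|\mc|/R$ isolated sites. Thus
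\[
\sum_{x\in S}O_x\ge|S'|-\frac{2r}R|S|-C_Rk.
\]

Next, take any $u\in\Lambda'\subseteq\Lambda$. Conditioning on the cluster of $u$ and using Lemma \ref{patlmm}(i), we get $\av O_{\Lambda'}\le\ep(r)+\av O_{\Lambda'\setminus\{u\}}$. Therefore, given the pattern on $S$, the conditional mean of $\sum_{x\notin S}O_x$ is at least
\[
\av O_{\Lambda\setminus S^+}\ge\av O_\Lambda-3^d\ep(r)|S|.
\]
Adding the two contributions and using \eqref{sprime},
\[
\av O_k-\av O\ge\Bigl(c-\frac{2r}R-3^d\ep(r)\Bigr)\av{|S|}_k-C_Rk.
\]
By Lemma \ref{uilmm}, we can choose $r$ and then $R$, independently of $L$, so that the bracket is at least $c/2$. Since $k=h^2N$, the claim follows from \eqref{oupper}.
\end{proof}

\subsection{Estimates for thin patterns}
For a pattern $\pi=(D,\eta,a_D)$, let $m(\pi)$ be its mass, let $V(\pi):=|D|+m(\pi)$, and let $\nu(\pi)$ be the number of components of $(D,\eta)$. Measure its overlap with a set $S$ by
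\[
\Xi(\pi,S):=\sum_{x\in D\cap S^{++}}(1+a_x^2).
\]
Let $h':=h/2C_1$, where $C_1$ is the constant in \eqref{zratio}.

\begin{lmm}\label{surgery}
There is a constant $K$ such that for large $L$,
\[
\biggl\langle\int p_\Lambda(\pi)\exp\bigl(h'm(\pi)-K\,\Xi(\pi,S)-K\nu(\pi)\log L\bigr)\,d\pi\biggr\rangle_k\le C,
\]
where the integral is over all patterns in $\Lambda$ with $m(\pi)\le L^{d-1+\delta/2}$.
\end{lmm}
\begin{proof}
\emph{Step 1: removing the overlap.} Condition on $S$, its pattern and the marks. Given $\pi$, let $I:=D\cap S^+$ and $P:=D\setminus S^+$. Let $\pi'$ be the restriction of $\pi$ to $P$, and let $A$ consist of the lexicographically first site of each component of $\pi$. These objects have the following properties:
\begin{itemize}
\item $I\subseteq S^+$, $P\cap S^+=\emptyset$ and $A\subseteq P\cup I$.
\item Every site of $P\cup I$ is joined to $A$ by a path in $P\cup I$, each of whose edges is open in $\pi'$ or has an endpoint in $I$.
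\end{itemize}
Call a triple $(\pi',I,A)$ with these properties \emph{admissible}, and let $n:=|(P\cup I)\cap S^{++}|$. Note that $\pi'$ has at most $|A|+2dn$ components.

By Lemma \ref{patlmm}(iii), closing the open edges of $\pi$ that touch $I$ costs a factor of at most $e^{2dJ\,\Xi(\pi,S)}$. There are at most $4^{dn}$ choices for this set of edges. After closing them and integrating over $(a_x)_{x\in I}$, we are left with at most $p_\Lambda(\pi')$. By Lemma \ref{patlmm}(ii), this is at most the conditional density of $\pi'$ under $\mu^k$. Finally, $n\le\Xi(\pi,S)$ and $h'm(I)\le\Xi(\pi,S)$. So the quantity to be bounded is at most
\begin{equation}\label{count}
\biggl\langle\sum_{(P,I,A)}e^{h'm(P)}\ep^nL^{-K|A|}\biggr\rangle_k,\quad\text{where }\ep:=4^de^{2dJ+1-K}.
\end{equation}
The sum is over admissible triples in which $P$ is a union of clusters of the configuration, with $m(P)\le L^{d-1+\delta/2}$.

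\emph{Step 2: adding marks.} By \eqref{range}, $h'm(P)\le k/10$. So the terms of degree greater than $k$ in the power series of $\prod_{\mc\subseteq P}\cosh(h'm(\mc))$ add up to at most $1/2$. Since $e^u\le2\cosh u$, we get
\[
e^{h'm(P)}\le2^{|A|+2dn+1}\sum_{j\le k}(h')^j\sum_{(n_\mc)}\prod_{\mc\subseteq P}\frac{m(\mc)^{n_\mc}}{n_\mc!},
\]
where $j$ is even and the inner sum is over even integers $n_\mc$ with total $j$. The clusters in $P$ are unmarked. Putting these marks on them produces a configuration with $k+j$ marks. If $\tilde S$ is its marked set, then $S=\tilde S\setminus P$, so the new configuration and $P$ determine the old configuration. By \eqref{marks}, the quantity \eqref{count} is at most
\begin{equation}\label{count2}
2\sum_{j\le k}(h')^j\frac{Z_{k+j}}{Z_k}\biggl\langle\sum_{(P,I,A)}(4^d\ep)^n(2L^{-K})^{|A|}\biggr\rangle_{k+j},
\end{equation}
where admissibility and $n$ are now defined using $S=\tilde S\setminus P$.

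\emph{Step 3: counting.} Fix a marked configuration, the set $A$ and the number $n$. We claim that there are at most $C^{n+|A|}$ choices of $(P,I)$. To see this, we reconstruct $(P,I)$ by asking yes-or-no questions. Initially, the sites of $A$ are discovered. Process each discovered site $x$ once, in a fixed order, as follows.
\begin{enumerate}[(1)]
\item For each cluster in $\tilde S$ within distance $2$ of $x$, ask whether it lies in $P$, unless this has been asked before. The answers determine whether $x\in S^+$ and whether $x\in S^{++}$.
\item If $x\in S^{++}$, ask which neighbors of $x$ lie in $P\cup I$, and discover them.
\item If $x\notin S^+$, then $x\in P$. Discover its whole cluster.
\end{enumerate}
An edge that touches $I$ has both endpoints in $S^{++}$. So by admissibility, the discovered set is exactly $P\cup I$, and the answers in (1) split it into $P$ and $I$. At most $2dn$ questions are asked in (2). In (1), each `yes' identifies a new cluster of $P$, which happens at most $|A|+2dn$ times. A `no' is possible only when $x\in S^{++}$, and so there are at most $5^dn$ such answers. This proves the claim.

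If $K$ is large, the inner sum in \eqref{count2} is therefore at most
\[
\sum_{n\ge0}(C\ep)^n\,(1+CL^{-K})^N\le4.
\]
By \eqref{zratio}, $(h')^jZ_{k+j}/Z_k\le2^{-j}$. This completes the proof.
\end{proof}

Let $T:=(\log L)^{0.45}$. Call a pattern $\pi$ \emph{thin} if $D\subseteq[-3L,3L]^d$ and
\[
V(\pi)\ge L,\quad m(\pi)\le L^{d-1+\delta/2},\quad\nu(\pi)\le L^{-1+\delta/4}V(\pi),\quad\sum_{x\in D}a_x^2\le2TV(\pi).
\]
For such a pattern, let $p^*(\pi):=\min_{|v|\le L}p_{\Lambda+v}(\pi)$.

\begin{lmm}\label{thinlmm}
For large $L$,
\[
\int_{\mathrm{thin}}p^*(\pi)\exp\bigl(L^{-1+3\delta/4}V(\pi)\bigr)\,d\pi\le1.
\]
\end{lmm}
\begin{proof}
Let $\ep$ be a small constant. First consider the patterns with $m(\pi)\le\ep|D|$. Such a pattern has at least $|D|-\nu(\pi)\ge|D|/2$ open edges, and at most $\sqrt\ep|D|$ sites with $a_x>\sqrt\ep$. So at least $|D|/4$ of its open edges have conditional probability at most $2J\ep$ of being open, given $\phi$. Each pair $(D,\eta)$ therefore has probability at most $(2J\ep)^{|D|/4}$. By the bound on $\nu(\pi)$, there are at most $C^s$ relevant pairs with $|D|=s$. Since $L\le V(\pi)\le2s$, these patterns contribute at most $\sum_{s\ge L/2}(C\ep^{1/4})^s\le1/2$, provided that $\ep$ is small enough.

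The other thin patterns satisfy $m(\pi)\ge cV(\pi)$. By translation, Lemma \ref{surgery} holds with $\Lambda$ and $S$ replaced by $\Lambda+v$ and $S+v$. Replace $p_{\Lambda+v}$ by the smaller function $p^*$, and average over $|v|\le L$. By Lemma \ref{marklmm}, the average of $\Xi(\pi,S+v)$ over $S$ and $v$ is at most
\[
\frac{5^d\av{|S|}_k}{L^d}\sum_{x\in D}(1+a_x^2)\le\frac{ChT}{\sqrt{\log L}}\,V(\pi)=o(h)V(\pi).
\]
By \eqref{range}, $\nu(\pi)\log L=o(h)V(\pi)$ as well. So Jensen's inequality gives
\[
\int p^*(\pi)e^{chV(\pi)}\,d\pi\le C,
\]
where the integral is over these patterns. Since $h\ge L^{-1+\delta}$ and $V(\pi)\ge L$, they contribute at most $1/2$ when $L$ is large.
\end{proof}

\subsection{Exponential decay of the clusters}
\begin{thm}\label{clusterthm}
For every finite $\Lambda\ni0$ and every $n$, $\mu_\Lambda(\diam(\mc_0)\ge n)\le Ce^{-cn}$.
\end{thm}
\begin{proof}
Write $\mc:=\mc_0$. We will fix a large $L$ at the end, and we may assume that $n\ge100L$. By monotonicity, we may let $\Lambda\uparrow\zz^d$. By Lemma \ref{uilmm}, it then suffices to bound the probability that $\diam(\mc)\ge n$ and $\dist(\mc,\Lambda^c)\ge10L$. We work on this event.

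For $i\in\zz^d$, let $Q_i:=Li+[0,L)^d$ and $B_i:=Li+[-3L,3L]^d$. Call $i$ occupied if $Q_i$ meets $\mc$. The occupied indices form a finite connected set. Let $\Sigma$ be the set of occupied $i$ that have a nearest neighbor $i'$ in the infinite component of the unoccupied indices. Then $\Sigma$ is connected when diagonal adjacency is allowed~\cite[Lemma 2.1]{dp}. Moreover, $|\Sigma|\ge n/L$, and the smallest box containing $\Sigma$ contains the origin. So there are at most $C^s$ possibilities for $\Sigma$ with $|\Sigma|=s$.

Let $j:=\lceil\sqrt{\log L}\,\rceil$ and $\rho:=\lceil(\log L)^3\rceil$. Call an index $i\in\Sigma$
\begin{itemize}
\item \emph{heavy}, if $m(\mc\cap B_i)>L^{d-1+\delta/2}$;
\item \emph{tall}, if $m(\mc\cap A_i)\ge jT$ for some $A_i\subseteq B_i$ with $|A_i|\le j$ and $\diam(A_i)\le\rho$;
\item \emph{ordinary}, if it is neither heavy nor tall.
\end{itemize}
There is a set $I\subseteq\Sigma$ with $|I|\ge c|\Sigma|$ whose members are all of one type and are at mutual distances at least $20$. When $|\Sigma|=s$, there are at most $C^s$ choices for $\Sigma$, $I$, the type and the neighbors $i'$. We will show that each choice has probability at most $2\ep_L^{|I|}$, where $\ep_L\to0$ as $L\to\infty$. The theorem then follows by fixing a large $L$ and summing over $s\ge n/L$.

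For the first two types, we use the fact that $\mc$ avoids $Q_{i'}\subseteq B_i$. Since the clusters have independent fair signs, for any $f$ we have
\begin{equation}\label{massmgf}
\Bigl\langle\exp\Bigl(\sum_{x\in\mc}f_xa_x\Bigr)\Bigr\rangle\le2\av{e^{\phi(f)}}.
\end{equation}

\emph{Heavy indices.} For a small constant $\ep$, let
\[
f:=\frac\ep L\sum_{i\in I}\bigl(1_{B_i}-|B_i|L^{-d}1_{Q_{i'}}\bigr).
\]
The part of $f$ in $B_i$ has zero sum and is bounded by $C\ep/L$. So it is the divergence of a field in $B_i$ that is bounded by $C\ep$. Also, $\|f\|_2^2\le CL^{d-2}|I|$. By Theorem \ref{fieldthm}(a), \eqref{massmgf} and Markov's inequality, the probability is at most
\[
2\exp\bigl((CL^{d-2}-\ep L^{d-2+\delta/2})|I|\bigr).
\]

\emph{Tall indices.} For large $L$, there are at most $L^{d+1}$ choices for each $A_i$. Fix these sets, and let $f_i:=1_{A_i}-|A_i|L^{-d}1_{Q_{i'}}$. This function has zero sum, and $\|f_i\|_{2d/(d+2)}\le2j^{5/6}$. By the Sobolev--Poincar\'e inequality, $|(f_i,u)|\le Cj^{5/6}\|\nabla u\|_{L^2(B_i)}$ for all $u$. So $\sum_{i\in I}\phi(f_i)$ has variance at most $Cj^{5/3}|I|$ under the Gaussian measure. By Gaussian domination and \eqref{massmgf}, the probability is at most
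\[
2\bigl(L^{d+1}\exp(-cT^2j^{1/3})\bigr)^{|I|}.
\]
This suffices, because $T^2j^{1/3}\ge(\log L)^{1.06}$.

\emph{Ordinary indices.} Let $i$ be ordinary. Let $V_i(t)$ be the sum of $1+a_x$ over all $x\in\mc$ with $|x-Li|\le t$. The cluster $\mc$ meets $Q_i$ and leaves $B_i$, so $V_i(2L)\ge L$. Also, $V_i(3L)\le CL^d$. Hence there is an integer $t_i\in(2L,3L-\rho]$ such that
\begin{equation}\label{cut}
V_i(t_i+\rho)\le(1+L^{-1+\delta/4})V_i(t_i-1),
\end{equation}
for otherwise $V_i$ would grow by a factor of at least $\exp(cL^{\delta/4}/\rho)$. Let $\pi_i$ be the restriction of the pattern of $\mc$ to the sites with $|x-Li|\le t_i$.

We claim that $\pi_i$, translated by $-Li$, is thin. The first two conditions are clear. By \eqref{cut}, $\pi_i$ has at most $L^{-1+\delta/4}V(\pi_i)$ sites at distance exactly $t_i$ from $Li$. Each component of $\pi_i$ contains such a site, which gives the third condition. For the fourth, note that $a_x\le jT$ on $\mc\cap B_i$. Among the sites of $\pi_i$ with $a_x\ge T$, take a maximal set at mutual distances greater than $\rho/2$. The balls of radius $\rho/4$ around its members are disjoint, and each contains at least $\rho/4$ sites of $\mc$. By \eqref{cut}, this set has at most $8V(\pi_i)/\rho$ members. Since $i$ is not tall, $\pi_i$ has at most $8jV(\pi_i)/\rho$ sites with $a_x\ge T$. Thus
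\[
\sum_{x\in\pi_i}a_x^2\le TV(\pi_i)+\frac{8j^3T^2}\rho V(\pi_i)\le2TV(\pi_i).
\]

Let $\xi_i$ be the set of open edges from $\pi_i$ to the rest of $\mc$. There are at most $L$ choices for $t_i$. Given $t_i$ and $\pi_i$, the set $\xi_i$ is contained in a known set of at most $2dL^{-1+\delta/4}V(\pi_i)$ edges. By Lemma \ref{patlmm}(iii), closing one of them costs a factor of at most $e^{2J(jT)^2}$. For large $L$, the number of choices times the total cost is at most $\exp(L^{-1+\delta/2}V(\pi_i))$.

Once these edges are closed, the rest of $\mc$ is the union of the clusters of their outer endpoints. So for given $\pi_i$ and $\xi_i$, different choices of the remaining pattern are disjoint events. Integrating over it leaves at most $p_\Lambda(\bigcup_i\pi_i)$. For any vectors $v_i$ with $|v_i|\le L$, the boxes $Li+v_i+[-5L,5L]^d$ lie in $\Lambda$ and are pairwise disjoint and non-adjacent. By Lemma \ref{patlmm}(ii), we may delete all other sites, after which the boxes are independent. Optimizing over the $v_i$ gives
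\[
p_\Lambda\Bigl(\bigcup_{i\in I}\pi_i\Bigr)\le\prod_{i\in I}p^*(\pi_i-Li).
\]
By Lemma \ref{thinlmm} and the bound $V(\pi)\ge L$, the probability is therefore at most
\[
\biggl(\int_{\mathrm{thin}}p^*(\pi)\exp\bigl(L^{-1+\delta/2}V(\pi)\bigr)\,d\pi\biggr)^{|I|}\le\exp\bigl(-\tfrac12L^{3\delta/4}|I|\bigr).
\]
This completes the proof.
\end{proof}

\subsection{Proofs of the lattice results}
We will use the following consequence of the FKG inequality~\cite{newman}. If $F$ and $F'$ are complex functions of $\phi$ with bounded derivatives, then
\begin{equation}\label{newman}
|\av{FF'}-\av F\av{F'}|\le4\sum_{x,y}\|\partial_xF\|_\infty\|\partial_yF'\|_\infty\av{\phi_x\phi_y}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{debyethm}]
By \eqref{twopt}, Theorem \ref{clusterthm} and the Cauchy--Schwarz inequality,
\begin{equation}\label{expdecay}
0\le\av{\phi_x\phi_y}_\Lambda\le Ce^{-c|x-y|}.
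\end{equation}
Equation \eqref{varid} shows that $w_\Lambda^{\mathrm{eff}}(x,y)=J\av{\phi_x\phi_y}_\Lambda$. This proves the first assertion.

Let $F$ be a function of the numbers $n_x^\pm$ of particles of each sign at the sites $x\in A$. Define
\[
\hat F(\phi):=\sum_{(n_x^\pm)}F\bigl((n_x^\pm)\bigr)\prod_{x\in A}\frac{z^{n_x^++n_x^-}}{n_x^+!\,n_x^-!}\,e^{i(n_x^+-n_x^-)\phi_x-2z\cos\phi_x}.
\]
The computation that gave \eqref{sg} shows that $\ee(F)=\av{\hat F}$ and $\ee(FF')=\av{\hat F\hat F'}$. The function $\hat F$ depends only on $(\phi_x)_{x\in A}$, and its derivatives are bounded by $C^{|A|}$. So the second assertion follows from \eqref{newman} and \eqref{expdecay}.
\end{proof}

By Lemma \ref{ginlmm}, $\av{e^{\phi(f)}}_\Lambda$ increases with $\Lambda$, and it is bounded by Gaussian domination. So $\phi$ converges in law to a translation invariant limit as $\Lambda\uparrow\zz^d$. The identity $\ee(F)=\av{\hat F}$ shows that the gas converges too. Equations \eqref{char}, \eqref{varid}, \eqref{newman} and \eqref{expdecay}, as well as Theorem \ref{fieldthm}, pass to the limit.

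\begin{proof}[Proof of Theorem \ref{surfthm}]
The upper bound on the variance follows from \eqref{varid}. For the lower bound, we work in a finite $\Lambda$. The law of $q$ on $\zz^\Lambda$ has weights $e^{-\beta(q,G_\Lambda q)/2}\prod_xp(q_x)$, where $p$ is the sequence of Fourier coefficients of $e^{2z\cos}$. The matrix \eqref{matrix} with $p'=p$ is positive semidefinite, so the proof of Lemma \ref{ginlmm} applies to this law. It shows that raising the quadratic form can only lower the variance of $(q,f)$.

Take a matching in $\Lambda$. Consider the subspace on which $q$ vanishes off the matching and $q_x=-q_y$ on each matched edge $xy$. On this subspace, $(q,G_\Lambda q)\le\|q\|_2^2/2$. So we may raise the form to $\|q\|_2^2$ on the subspace and, by a limiting argument, to infinity off it. The matched edges then carry i.i.d.\ nondegenerate charges. Since $\partial A$ contains a matching with at least $|\partial A|/2d$ edges, we get $\var(X(A))\ge c|\partial A|$.

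Next, suppose that $|A|\to\infty$, so that $|\partial A|\to\infty$. Fix $\theta\in\rr$, and let
\[
f:=\frac{\theta1_A}{\sqrt{\var(X(A))}},\qquad g:=-J\Delta f.
\]
Then $\|g\|_2$ is bounded, while $\|g\|_\infty$ and $\|\nabla f\|_\infty$ tend to zero. Partition $\zz^d$ into cubes $B$ of side-length $b$. By \eqref{expdecay} and averaging over translates, we may choose the partition so that the sum of $|g_xg_y|\av{\phi_x\phi_y}$ over all $x$ and $y$ in different cubes is $O(1/b)$. By repeated use of \eqref{newman}, replacing the variables $\phi(g1_B)$ by independent copies changes the characteristic function of $\phi(g)$, at any fixed point, by $O(1/b)$. It also changes the variance by $O(1/b)$. For fixed $b$, Lyapunov's condition holds, because
\[
\sum_B\av{|\phi(g1_B)|^3}\le C\sum_B\|g1_B\|_2^3\to0.
\]
So $\phi(g)$ is asymptotically Gaussian. By Theorem \ref{fieldthm}(a), $\av{e^{2\phi(g)}}$ stays bounded. Hence $\av{e^{\phi(g)}}=e^{\av{\phi(g)^2}/2}+o(1)$. By \eqref{char} and \eqref{varid}, this gives $\ee(e^{i(q,f)})\to e^{-\theta^2/2}$, which is the central limit theorem.

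Finally, \eqref{varid} and \eqref{expdecay} show that $\ee(q_0q_v)$ decays exponentially in $v$ and sums to zero. Therefore
\[
\var(X(A))=-\frac12\sum_v\ee(q_0q_v)\,|A\,\triangle\,(A+v)|.
\]
Let $A=LU\cap\zz^d$ and $v\ne0$. By convexity, each coset of $v\zz$ that meets $A$ contributes exactly two points to $A\,\triangle\,(A+v)$. Projecting along $v$ shows that the number of such cosets is $(\frac12+o(1))L^{d-1}\int_{\partial U}|v\cdot\nu|$. Since $|A\,\triangle\,(A+v)|\le d|v||\partial A|$, the dominated convergence theorem completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ab} {\sc Aizenman, M.} and {\sc Barsky, D.~J.} (1987). Sharpness of the phase transition in percolation models. {\it Comm. Math. Phys.,} {\bf 108}, 489--526.

\bibitem{bbny} {\sc Bauerschmidt, R., Bourgade, P., Nikula, M.} and {\sc Yau, H.-T.} (2019). The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem. {\it Adv. Theor. Math. Phys.,} {\bf 23}, 841--1002.

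\bibitem{brydges} {\sc Brydges, D.~C.} (1978). A rigorous approach to Debye screening in dilute classical Coulomb systems. {\it Comm. Math. Phys.,} {\bf 58}, 313--350.

\bibitem{bf} {\sc Brydges, D.~C.} and {\sc Federbush, P.} (1980). Debye screening. {\it Comm. Math. Phys.,} {\bf 73}, 197--246.

\bibitem{bm} {\sc Brydges, D.~C.} and {\sc Martin, Ph.~A.} (1999). Coulomb systems at low density: a review. {\it J. Stat. Phys.,} {\bf 96}, 1163--1330. {\it arXiv:cond-mat/9904122.}

\bibitem{chatterjee} {\sc Chatterjee, S.} (2019). Rigidity of the three-dimensional hierarchical Coulomb gas. {\it Probab. Theory Related Fields,} {\bf 175}, 1123--1176.

\bibitem{cdh} {\sc Cipriani, A., Dan, B.} and {\sc Hazra, R.~S.} (2026). Localisation and delocalisation of the integer-valued membrane model. {\it arXiv:2610.41925.}

\bibitem{ch} {\sc Cohen, A.} and {\sc Hern\'andez, F.} (2025). A simple bound on fluctuations in the 3D Coulomb gas. {\it arXiv:2510.27129.}

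\bibitem{dl} {\sc D'Alimonte, L.} and {\sc Lammers, P.} (2026). Free energy analyticity of the disordered XY model and Debye screening in the 2D Coulomb gas. {\it arXiv:2603.28734.}

\bibitem{dp} {\sc Deuschel, J.-D.} and {\sc Pisztora, \'A.} (1996). Surface order large deviations for high-density percolation. {\it Probab. Theory Related Fields,} {\bf 104}, 467--482.

\bibitem{drt} {\sc Duminil-Copin, H., Raoufi, A.} and {\sc Tassion, V.} (2019). Sharp phase transition for the random-cluster and Potts models via decision trees. {\it Ann. of Math.,} {\bf 189}, 75--99.

\bibitem{fp} {\sc Fr\"ohlich, J.} and {\sc Park, Y.~M.} (1978). Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems. {\it Comm. Math. Phys.,} {\bf 59}, 235--266.

\bibitem{fs} {\sc Fr\"ohlich, J.} and {\sc Spencer, T.} (1981). The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. {\it Comm. Math. Phys.,} {\bf 81}, 527--602.

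\bibitem{gs} {\sc Ganguly, S.} and {\sc Sarkar, S.} (2019). Ground states and hyperuniformity of the hierarchical Coulomb gas in all dimensions. {\it arXiv:1904.05321.}

\bibitem{ginibre} {\sc Ginibre, J.} (1970). General formulation of Griffiths' inequalities. {\it Comm. Math. Phys.,} {\bf 16}, 310--328.

\bibitem{gm} {\sc G\"opfert, M.} and {\sc Mack, G.} (1982). Proof of confinement of static quarks in 3-dimensional $U(1)$ lattice gauge theory for all values of the coupling constant. {\it Comm. Math. Phys.,} {\bf 82}, 545--606.

\bibitem{hutchcroft} {\sc Hutchcroft, T.} (2020). New critical exponent inequalities for percolation and the random cluster model. {\it Probab. Math. Phys.,} {\bf 1}, 147--165.

\bibitem{imbrie} {\sc Imbrie, J.~Z.} (1983). Debye screening for jellium and other Coulomb systems. {\it Comm. Math. Phys.,} {\bf 87}, 515--565.

\bibitem{kosterlitz} {\sc Kosterlitz, J.~M.} (1977). The $d$-dimensional Coulomb gas and the roughening transition. {\it J. Phys. C,} {\bf 10}, 3753--3760.

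\bibitem{lr} {\sc Lachi\`eze-Rey, R.} (2026). From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes. {\it arXiv:2606.22940.}

\bibitem{lo} {\sc Lammers, P.} and {\sc Ott, S.} (2021). Delocalisation and absolute-value-FKG in the solid-on-solid model. {\it arXiv:2101.05139.}

\bibitem{leble} {\sc Lebl\'e, T.} (2021). The two-dimensional one-component plasma is hyperuniform. {\it arXiv:2104.05109.}

\bibitem{ls} {\sc Lebl\'e, T.} and {\sc Serfaty, S.} (2018). Fluctuations of two dimensional Coulomb gases. {\it Geom. Funct. Anal.,} {\bf 28}, 443--508.

\bibitem{lebowitz83} {\sc Lebowitz, J.~L.} (1983). Charge fluctuations in Coulomb systems. {\it Phys. Rev. A,} {\bf 27}, 1491--1494.

\bibitem{martin88} {\sc Martin, Ph.~A.} (1988). Sum rules in charged fluids. {\it Rev. Mod. Phys.,} {\bf 60}, 1075--1127.

\bibitem{my80} {\sc Martin, Ph.~A.} and {\sc Yalcin, T.} (1980). The charge fluctuations in classical Coulomb systems. {\it J. Stat. Phys.,} {\bf 22}, 435--463.

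\bibitem{newman} {\sc Newman, C.~M.} (1980). Normal fluctuations and the FKG inequalities. {\it Comm. Math. Phys.,} {\bf 74}, 119--128.

\bibitem{pv} {\sc Panagiotis, C.} and {\sc Veitch, W.} (2026). Subcritical sharpness for real-valued spin models. {\it arXiv:2605.31344.}

\bibitem{rsd} {\sc Regev, O.} and {\sc Stephens-Davidowitz, N.} (2017). An inequality for Gaussians on lattices. {\it SIAM J. Discrete Math.,} {\bf 31}, 749--757.

\bibitem{serfaty} {\sc Serfaty, S.} (2023). Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature. {\it Ann. Inst. H. Poincar\'e Probab. Statist.,} {\bf 59}, 1074--1142.

\bibitem{sl} {\sc Stillinger, F.~H.} and {\sc Lovett, R.} (1968). General restriction on the distribution of ions in electrolytes. {\it J. Chem. Phys.,} {\bf 49}, 1991--1994.

\bibitem{vanneuville} {\sc Vanneuville, H.} (2023). Exponential decay of the volume for Bernoulli percolation via stochastic comparison. {\it arXiv:2304.12110.}

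\end{thebibliography}
\end{document}
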